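\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}

\title{Casson handles must ramify doubly exponentially}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that if the Whitehead double of the trefoil, or any knot with positive instanton $\tau$ invariant, bounds a Casson handle in the four-ball, then the $n$th stage of the handle has more than $2^{2^{n-c}}$ kinks for all $n>c$, where $c$ depends only on the knot. Bounds of the same form hold for Casson handles inside a finite positive tower and inside the $K3$ surface. The obstruction comes from twisted iterated Whitehead doubles of the unknot.
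\end{abstract}

\maketitle

\section{Introduction}

In \cite{Casson} Casson introduced a substitute for the embedded Whitney disks which are missing in dimension four. One thickens an immersed disk to a \emph{kinky handle}, attaches a new kinky handle along a loop through each of its double points, or \emph{kinks}, and repeats. The first $n$ stages form a \emph{Casson tower} of height $n$, and the infinite construction yields a \emph{Casson handle}. Freedman \cite{Freedman} proved that every Casson handle is homeomorphic to an open $2$-handle. There are three basic situations in which Casson handles are known to exist. Every topologically slice knot bounds one in the four-ball \cite{Quinn,Gompf3}, every sufficiently tall tower contains one \cite{Freedman}, and the hyperbolic summands of the intersection form of the $K3$ surface are carried by them \cite{Casson}. The constructions create new kinks at an enormous rate, and little is known about how many are really needed:

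\begin{enumerate}
\item Kinks in the first stage can be unavoidable, and there are uncountably many diffeomorphism types of Casson handles. This is due to Gompf \cite{Gompf1,Gompf2}.
\item Bi\v{z}aca \cite{Bizaca1} made Freedman's reimbedding theorem explicit. This gives an upper bound on the number of kinks, which grows much faster than exponentially with the stage.
\item For some purposes the simplest Casson handle $CH_+$, with a single positive kink in each stage, is enough. It is exotic \cite{Bizaca2}, and exotic $\R^4$'s can be built from it \cite{BG}. See also \cite{EHL}.
\item For certain decompositions of the form of the $K3$ surface, the Casson handles cannot be of \emph{bounded type}, a class which contains the periodic handles. This was proved by Kato \cite{Kato}, by extending Taubes's gauge theory on periodic ends \cite{Taubes}.
\end{enumerate}

\bigskip
\noindent These results leave open the following:

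\bigskip
\noindent{\bf Question:} In the three situations above, can the Casson handles always be chosen with a bounded number of kinks on each kinky handle, or at least with a number of kinks that grows only exponentially with the stage? In particular, does the Whitehead double of the trefoil bound $CH_+$?
\bigskip

We will show that the answer is no in all three cases. For a kinky handle $v$ in a tower, let $|v|$ be its stage and $k(v)$ its number of positive kinks. A \emph{positive branch} of a tower of height $n\le\infty$ is a sequence of kinky handles $v_1,v_2,\dots$, one from each stage, in which $v_{i+1}$ is attached at a positive kink of $v_i$. Given an integer $c\ge 1$, we call the branch \emph{$c$-fast} if
$$k(v_i)>2^{2^{i-c}}\qquad\text{for all } i>c.$$
A knot $K$ \emph{bounds} a tower if the tower embeds smoothly in $B^4$, preserving orientation, and meets $S^3$ in its attaching region, with attaching circle $K$. Let $h$ denote Fr{\o}yshov's instanton invariant, with the sign convention of \cite{NST}.

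\begin{theorem}\label{thm:knot}
Let $K$ be a knot with $h(S^3_1(K))<0$. There is an integer $c$ such that every Casson tower and every Casson handle bounded by $K$ has a $c$-fast positive branch.
\end{theorem}

By work of Baldwin and Sivek \cite[Proposition 9.2]{BS2}, the hypothesis holds whenever their concordance invariant $\tau^\sharp(K)$ is positive. This includes all non-trivial strongly quasipositive knots \cite{BS1}, and hence all iterated positive Whitehead doubles of the right-handed trefoil \cite{Rudolph}. These doubles are topologically slice, so they do bound Casson handles. The other two situations behave in the same way:

\begin{theorem}\label{thm:tower}
Let $Q$ be a Casson tower of finite height $\ell$ with a positive branch whose last handle has a positive kink. Then every Casson handle embedded in $Q$ with the same attaching region has a $c$-fast positive branch, where $c$ depends only on $\ell$.
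\end{theorem}

\begin{theorem}\label{thm:K3}
There is an absolute constant $c$ with the following property. Let $X$ be a closed, smooth, simply connected four-manifold with intersection form $p(-E_8)\oplus qH$, where $p\ge1$. Suppose that $qH$ is carried by a smooth four-ball in $X$ together with $2q$ disjoint Casson handles, attached to it along a split union of $q$ zero-framed Hopf links. Then for at least one of the Hopf links, both Casson handles have $c$-fast positive branches.
\end{theorem}

The $K3$ surface is the case $p=2$, $q=3$. To our knowledge, no lower bound on the rate of growth, beyond Kato's exclusion of bounded type, was previously known in any of the three settings.

Twisted Whitehead doubles were used by Hedden and Ording \cite{HO}, following Livingston and Naik \cite{LN}, to separate the invariants $\tau$ and $s$. They regard the twisting of a Whitehead double as a variable, move it by crossing changes, and find the threshold at which an invariant responds. We consider a similar threshold for iterated doubles and the instanton invariant $r_0$ of Nozaki, Sato and Taniguchi \cite{NST}, a relative of Daemi's invariant $\Gamma$ \cite{Daemi}. If we cut a tower off at a kinky handle $v$ and blow up its kinks, they turn into $-4k(v)$ twists at the bottom of an iterated double. We then ask how many twists are needed before $r_0$ drops below a given level. The threshold is at least doubly exponential, because the size of the holonomy around a meridian is squared at each doubling. Where \cite{HO} counts ranks along a chain of skein sequences, we count Yang--Mills energy along a chain of Whitehead link exteriors.

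Several ideas are borrowed. Blowing up kinks to obtain definite cobordisms goes back to Cochran and Gompf \cite{CG}, and was applied to Casson towers by Ray \cite{Ray}. The principle that finite energy cannot pay for infinitely many copies of a fixed piece is Taubes's \cite{Taubes}. To apply it when the number of kinks is unbounded we shrink parts of the metric, which is a crude form of the adiabatic limit of Dostoglou and Salamon \cite{DS}.

Finally, we do not compute the constants $c$, and we prove no matching upper bound. It would be interesting to know whether doubly exponential growth can always be achieved.

\section{Computation}

\subsection{From kinks to twists}

Let $D(K,t)$ be the $t$-twisted positive Whitehead double of $K$, and let $U$ be the unknot. To blow up will mean to take a connected sum with $\CPbar$.

We recall the structure of a kinky handle $v$ from \cite{Casson} and \cite[Chapters 6 and 9]{GS}. Its attaching circle is framed so that the core disk has self-intersection number zero. The handle is a boundary sum of copies of $S^1\times B^3$, one for each kink. In its boundary lie disjoint framed solid tori $V_j$, one around each $S^1$ factor. The attaching circle is the connected sum of Whitehead curves $W_j\subset V_j$, and undoing the clasp of $W_j$ produces the $j$th kink. The next stage is attached along framed parallel copies of the cores of the $V_j$.

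A \emph{truncation} of a tower $Q$ of height $n\le\infty$ is a finite rooted tree $S$ of kinky handles of $Q$, some of which are designated as \emph{ends}, such that:
\begin{itemize}
\item the root is the first stage of $Q$, and is not an end;
\item an end has no children;
\item any other $v\in S$ has $k(v)$ children, namely the handles attached at its positive kinks.
\end{itemize}
We say that $S$ has \emph{delay} $c$ if every end $u$ satisfies
\begin{equation}\label{eq:delay}
|u|>c\qquad\text{and}\qquad k(u)\le 2^{2^{|u|-c}}.
\end{equation}

\begin{lemma}\label{lem:konig}
If $Q$ has no $c$-fast positive branch, then it has a truncation of delay $c$.
\end{lemma}

\begin{proof}
Follow all positive kinks from the first stage. Stop on reaching a handle which satisfies \eqref{eq:delay}, and declare it an end. If $n$ is finite, then every handle of stage $n$ that we reach is an end, since otherwise it would complete a $c$-fast branch. If $n=\infty$, then the resulting tree has no infinite branch for the same reason, so it is finite by K\"onig's lemma.
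\end{proof}

To each $v\in S$ we assign a framed knot $(K_v,f_v)$ by the rule
$$(K_v,f_v)=\left\{\begin{array}{ll}
(U,-4k(v)) & \text{if $v$ is an end,}\\[2pt]
\big(\#_u\, D(K_u,f_u),\ 0\big) & \text{otherwise,}
\end{array}\right.$$
where $u$ runs over the children of $v$, and an empty sum is the unknot. Write $K_S$ for the knot assigned to the root.

\begin{prop}\label{prop:annulus}
Let $S$ be a truncation of $Q$. After finitely many blow-ups, $Q$ contains a four-ball $B$ in its interior and an embedded annulus outside $B$ which joins the attaching circle to $K_S\subset\partial B$. The annulus carries the framing of the attaching circle to the zero framing. Its union with a Seifert surface for $K_S$ has intersection number zero with every exceptional sphere.
\end{prop}

\begin{proof}
Working towards the root, we construct for each $v\in S$ a ball $B_v$ and an annulus $A_v$ in the blown-up part of $Q$ that starts at $v$. The annulus will join the framed attaching circle of $v$ to $(K_v,f_v)\subset \partial B_v$. The assertion about exceptional spheres will hold whenever $v$ is not an end.

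Suppose $v$ is an end. Blow up all the double points of its core. The proper transform is an embedded disk. It has intersection number $\pm2$ with the exceptional sphere at a positive kink, and $0$ with the one at a negative kink. Its self-intersection number is therefore $-4k(v)$. Removing a small ball centered on the disk leaves an annulus to $(U,-4k(v))$.

Suppose $v$ is not an end. In a collar of $\partial v$, saddle moves give a planar cobordism from the attaching circle to the union of the $W_j$. If the $j$th kink is negative, cap $W_j$ off by a disk with one negative double point, and blow this point up. If it is positive, let $u$ be the corresponding child. The core of $V_j$ is joined to the attaching circle of $u$ by a framed annulus, which we push into $v$ beneath the surface constructed so far and then continue by $A_u$. Carry $W_j$ along the normal bundle of this annulus. It arrives in $\partial B_u$ as $D(K_u,f_u)$.

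We now have an embedded planar surface whose boundary consists of the attaching circle and these doubles. Join the balls $B_u$ by tubes along arcs in the surface to form a single ball $B_v$. (If there are no children, let $B_v$ be a small ball centered on the surface.) What remains of the surface is an annulus $A_v$ ending on $K_v$.

Each $W_j$ bounds a surface in $V_j$. So the annulus traced out by $W_j$, capped off by a Seifert surface for $D(K_u,f_u)$, is homologous to a surface in $V_j$. It follows that $A_v$, capped off by a Seifert surface, has intersection number zero with every exceptional sphere. It is then homologous to the core of $v$, so the framing induced on $K_v$ is zero.
\end{proof}

\subsection{Computation of holonomy}

For $g\in SU(2)$, let $|g|$ be the operator norm of $g-1$. This function is subadditive, is at most $2$, and is invariant under conjugation and inversion. It satisfies the classical estimate $|[g,g']|\le 2|g||g'|$. When a representation of a fundamental group into $SU(2)$ is understood, we write $|\gamma|$ for the size of the image of a loop $\gamma$.

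Let $M$ be the exterior of the Whitehead link. Let $a,b$ be the meridians of the pattern and of the axis, and let $\lambda_a,\lambda_b$ be the corresponding longitudes.

\begin{lemma}\label{lem:whitehead}
Every representation $\pi_1(M)\to SU(2)$ satisfies
$$|\lambda_a|\le 4|a||b|^2,\qquad |\lambda_b|\le 4|a|^2|b|.$$
\end{lemma}

\begin{proof}
The Whitehead link is the two-bridge link of type $(8,3)$. In the standard presentation of its group, the longitude is given up to inversion by
$$\lambda_a=bab^{-1}a^{-1}b^{-1}aba^{-1}=[b,[a,b^{-1}]].$$
This gives the first inequality. The second follows from the symmetry which exchanges the two components.
\end{proof}

Let $E_v$ be the exterior of $K_v$. If $u$ is a child of $v$, then $E_v$ contains the exterior of $D(K_u,f_u)$, and these submanifolds are disjoint for different children. Each of them has the form $M_u\cup E_u$, where $M_u$ is a copy of $M$. The curve $\lambda_b$ is glued to the meridian of $K_u$, and $b$ is glued to its $f_u$-framed longitude. The curve $a$ is a meridian of $K_v$, and the longitude of $K_v$ is a product of conjugates of the curves $\lambda_a$, one for each child.

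Given a representation, let $x_v$ and $y_v$ be the sizes of the meridian and of the $f_v$-framed longitude of $K_v$. Lemma \ref{lem:whitehead} has two consequences. First,
\begin{equation}\label{eq:down}
x_u\le 4x_v^2\,y_u\qquad\text{for every child $u$ of $v$.}
\end{equation}
Second, if $v$ is not an end,
\begin{equation}\label{eq:up}
y_u=0\text{ for all children $u$ of $v$}\quad\Longrightarrow\quad y_v=0.
\end{equation}

\begin{prop}\label{prop:threshold}
Let $S$ have delay $c$, and let $v\in S$ with $|v|\le c$. If a representation $\pi_1(E_v)\to SU(2)$ has $x_v\le 1/16$, then $y_v=0$.
\end{prop}

\begin{proof}
Since $y_u\le2$, inequality \eqref{eq:down} shows that $8x$ is at most squared on passing from a vertex to a child. Hence a descendant $w$ of $v$, lying $d\ge0$ stages beyond it, has $8x_w\le 2^{-2^d}$.

Let $u$ be an end lying $d\ge1$ stages beyond $v$, and let $w$ be its parent. Then $x_w^2\le 2^{-2^d}/64$. Also $k(u)\le 2^{2^d}$, by \eqref{eq:delay} and the assumption $|v|\le c$. In the solid torus $E_u$, the framed longitude is the $(-4k(u))$th power of the meridian. Therefore
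$$y_u\le 4k(u)x_u\le 16k(u)x_w^2\,y_u\le \tfrac14 y_u,$$
and so $y_u=0$. This holds for all ends beyond $v$, and repeated use of \eqref{eq:up} gives $y_v=0$.
\end{proof}

\subsection{A lower bound for energy}

Let $Y$ be an integer homology sphere with a Riemannian metric $g$. We use the norm $|\xi|^2=-\mathrm{tr}\,\xi^2$ on $\mathfrak{su}(2)$, so that an instanton of charge one has energy $8\pi^2$. The \emph{energy} of a path $A(t)$ of $SU(2)$ connections over $I\times P$, where $I\subset\R$ and $P\subset Y$, is
$$\int_I\Big(\|\dot A(t)\|^2_{L^2(P)}+\|F_{A(t)}\|^2_{L^2(P)}\Big)\,dt.$$
It is unchanged if lengths and time are rescaled by the same factor.

Call a number $R$ \emph{sufficient} for $(Y,g)$ if, for all $\epsilon,L>0$, there is a path $A(t)$, $t\in\R$, with the following properties:
\begin{itemize}
\item at some time it is within $\epsilon$, in $L^2$, of a flat connection with non-trivial holonomy;
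\item at some time it is within $\epsilon$ of a flat connection with trivial holonomy;
\item its energy over $I\times Y$ is at most $R$ whenever $I$ has measure at most $L$.
\end{itemize}
The restriction on $I$ is there to accommodate perturbed instantons. Define
$$\En(Y)=\sup_g\ \inf\{R \mid R\text{ is sufficient for }(Y,g)\}\in[0,\infty].$$
The following proposition is the main step of the paper.

\begin{prop}\label{prop:energy}
There is an absolute constant $\delta>0$ with the following property. Let $S_1,\dots,S_q$ be truncations of delay $c$. Let $Y$ be a homology sphere which contains disjoint copies of the exteriors of the knots $K_{S_i}$, and suppose that their longitudes normally generate $\pi_1(Y)$. Then
$$\En(Y)\ge (c-1)\delta.$$
\end{prop}

\begin{proof}
For a connection on $T=\R^2/\Z^2$, let $x$ and $y$ be the mean sizes of the holonomy around the circles parallel to the first and second coordinate axes. The holonomies of two connections around a loop differ by at most the integral of their difference along the loop. So $x$ and $y$ are gauge invariant Lipschitz functions on $L^2(T)$.

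We will use the following consequence of Uhlenbeck's compactness theorem \cite{Uhlenbeck}, \cite[Theorem A]{Wehrheim}.
\begin{quote}
$(*)$ On a compact Riemannian three-manifold $P$, a connection whose curvature is sufficiently small in $L^2$ is gauge equivalent to one which is as close as we wish to a flat connection, in both $L^2(P)$ and $L^2(\partial P)$.
\end{quote}
Indeed, a sequence with curvature tending to zero has a subsequence which, after gauge transformations, converges weakly in $L^2_1$ to a flat connection. The maps from $L^2_1(P)$ to $L^2(P)$ and to $L^2(\partial P)$ are compact.

\medskip
\noindent{\em The constant $\delta$.} Put $\epsilon_0=1/2000$. Fix a metric on $M$ which is a product near the boundary. Identify the boundary torus of the axis with $T$, so that the coordinate axes are $\lambda_b$ and $b$. Let $\bar x(A)$ be the mean of $x$ over the parallel tori in a fixed collar of $T$. This is a Lipschitz function on $L^2(M)$. Using this fact and $(*)$, choose $\delta>0$ so small that:
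\begin{enumerate}
\item[(a)] if a path has energy at most $\delta$ over $[0,1]\times M$, then $\bar x$ varies by at most $\epsilon_0$ over $[0,1]$;
\item[(b)] if $\|F_A\|^2_{L^2(M)}\le4\delta$, then there is a representation of $\pi_1(M)$ for which $\bar x(A)$ and $x(A|_T)$ are within $\epsilon_0$ of $|\lambda_b|$, and $y(A|_T)$ is within $\epsilon_0$ of $|b|$.
\end{enumerate}

\medskip
\noindent{\em The metric.} Put $R_0=(c-1)\delta$. For each vertex $v$ of one of the $S_i$ with $2\le|v|\le c$, insert a neck $N_v=T\times[0,1]$ between $M_v$ and $E_v$.

\medskip
\noindent{\bf Claim:} Suppose $E_v$ is given a metric which is a product near the boundary. Then $M_v\cup N_v\cup E_v$ has a metric which equals the fixed metric on $M_v$, is a constant multiple of the given metric on $E_v$, and satisfies:
\begin{enumerate}
\item[(c)] if $\|F_A\|^2_{L^2(N_v\cup E_v)}\le 4R_0$, then there is a representation of $\pi_1(E_v)$ for which $x_v$ and $y_v$ are within $\epsilon_0$ of the values of $x$ and $y$ on the torus $M_v\cap N_v$.
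\end{enumerate}

\medskip
Multiplying lengths in $E_v$ by $\eta$ multiplies $\|F_A\|^2_{L^2(E_v)}$ by $\eta^{-1}$. So if $\eta$ is small, the bound in (c) makes the curvature as small as we wish in the original metric. By $(*)$ we can fix $\eta$ so that the values of $x$ and $y$ on $\partial E_v$ are within $\epsilon_0/2$ of those of a flat connection on $E_v$.

Next give $N_v$ the metric $w^2ds^2+g_s$, where $w>0$ is a constant. Here $g_s$ is a path of metrics on $T$, constant near its ends, which joins the boundary metrics of $M_v$ and of the rescaled $E_v$. In a gauge on $N_v$ with no $ds$ component we have $\partial_sA=F_A(\partial_s,\cdot)$. Hence the values of $x$ and $y$ at the two ends of the neck differ by at most
$$C\int_0^1\!\!\int_T |F_A(\partial_s,\cdot)|\ \le\ C'w^{1/2}\|F_A\|_{L^2(N_v)},$$
where $C$ and $C'$ depend on the $g_s$ but not on $w$. For small $w$ this is less than $\epsilon_0/2$, which proves the claim.

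Apply the claim first to the vertices of stage $c$, with arbitrary metrics on their $E_v$. Then apply it to the vertices of stages $c-1,\dots,2$ in turn, each time choosing on $E_v$ a metric which extends those already constructed for the children of $v$. Finally, extend the result over $Y$. We obtain a metric $g$ in which each $M_v\cup N_v\cup E_v$ is a rescaled copy of the model given by the claim. Let $\sigma_v$ be the factor by which its lengths have been multiplied, and let $\bar x_v$ denote the function $\bar x$ on $M_v$.

\medskip
\noindent{\em The energy of a path.} Suppose that some $R<R_0$ is sufficient for $(Y,g)$. Take a corresponding path $A(t)$, with $L=c\max_v\sigma_v$ and with $\epsilon$ small. Fix a stage $i$ with $2\le i\le c$.

Consider the non-trivial flat connection which the path approaches. It has $y_v\ne0$ for some vertex $v$ of stage $i$. Otherwise \eqref{eq:up} would show that it kills the longitudes of all the roots, and these normally generate $\pi_1(Y)$. By Proposition \ref{prop:threshold}, this vertex has $x_v>1/16$. The path also approaches a trivial connection. So, provided $\epsilon$ is small enough for the metric $g$, there is a time $t_i$ with
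$$\bar x_v(A(t_i))=1/32.$$
Put $I_i=[t_i,t_i+\sigma_v]$. We show that the energy over $I_i\times M_v$ exceeds $\delta$.

Suppose it does not. Rescale lengths and time so that $\sigma_v=1$. By (a), $\bar x_v$ stays within $\epsilon_0$ of $1/32$ throughout $I_i$. The times in $I_i$ at which $\|F\|^2_{L^2(M_v)}>4\delta$ have measure at most $1/4$. The same is true of the times at which $\|F\|^2_{L^2(N_v\cup E_v)}>4R_0$, because the energy over $I_i\times Y$ is at most $R_0$. So at some time both (b) and (c) apply.

The representation of $\pi_1(M_v)$ given by (b) has $|\lambda_b|$ within $2\epsilon_0$ of $1/32$. By Lemma \ref{lem:whitehead} it also has $|b|\ge|\lambda_b|/16$. The representation of $\pi_1(E_v)$ given by (c) therefore satisfies
$$x_v\le \tfrac1{32}+4\epsilon_0<\tfrac1{16},\qquad
y_v\ge \tfrac1{16}\big(\tfrac1{32}-2\epsilon_0\big)-2\epsilon_0>0.$$
This contradicts Proposition \ref{prop:threshold}.

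Thus each of the stages $i=2,\dots,c$ provides a region $I_i\times M_v$ of energy greater than $\delta$. These regions are disjoint, since the $M_v$ are. The union of the $I_i$ has measure at most $L$. Hence $R\ge(c-1)\delta=R_0$, a contradiction.
\end{proof}

\noindent{\bf Remark:} The number of kinks affects the metric but not $\delta$. The argument also makes no use of the anti-self-duality equation, which enters only in the upper bounds below.

\subsection{Casson handles bounded by knots}

We recall the properties of $r_0$ that we need. The Chern--Simons functional is normalized to have period one and to vanish at the trivial connection $\theta$.

\begin{theorem}[Nozaki--Sato--Taniguchi \cite{NST}]\label{thm:NST}
There is an invariant $r_0(Y)\in(0,\infty]$ of oriented homology spheres with the following properties.
\begin{enumerate}
\item If $W$ is a negative definite cobordism with $\partial W=Y_1\sqcup -Y_2$, then $r_0(Y_2)\le r_0(Y_1)$.
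\item If $h(S^3_1(K))<0$, then $r_0(S^3_1(K))<\infty$.
\item Let $r>r_0(Y)$ be a regular value of the Chern--Simons functional. For every metric, and every sufficiently small regular holonomy perturbation, there is a perturbed gradient trajectory to $\theta$ from an irreducible critical point at which the perturbed functional is less than $r$.
\end{enumerate}
\end{theorem}

For (1) and (2), see Theorems 1.1 and 5.12 of \cite{NST}. Part (3) is contained in the definition of the invariant. Namely, the trajectories in (3) are counted by a cocycle in the filtered instanton complex, and $r_0(Y)$ is the supremum of the $r$ for which the class of this cocycle vanishes.

\begin{lemma}\label{lem:r0}
$\En(Y)\le 8\pi^2r_0(Y)$.
\end{lemma}

\begin{proof}
Fix a metric and a number $r$ as in (3). In temporal gauge, the trajectory in (3) solves $\dot A=\pm *F_A+V(A)$, where $\nu=\sup_A\|V(A)\|_{L^2}$ can be made as small as we wish. Moreover $\int_\R\|\dot A\|^2dt\le 4\pi^2r+o(1)$ as the perturbation tends to zero. Since $\|F_A\|\le\|\dot A\|+\nu$, the energy over a set of times of measure at most $L$ is at most $8\pi^2r+o(1)$.

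As the perturbation tends to zero, the perturbed critical points approach flat connections. The irreducible ones stay away from $\theta$, because $\theta$ is non-degenerate on a homology sphere; see \cite[Chapter 5]{Donaldson}. Hence every $R>8\pi^2r$ is sufficient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:knot}]
By Theorem \ref{thm:NST}(2), we can choose $c$ with
$$(c-1)\delta>8\pi^2r_0(S^3_1(K)).$$
Suppose that $K$ bounds a tower or a Casson handle with no $c$-fast positive branch. Let $S$ be a truncation of delay $c$, as in Lemma \ref{lem:konig}.

Proposition \ref{prop:annulus} gives a null-homologous annulus from $K_S$ to $K$ in a blow-up of $S^3\times[0,1]$. Performing $+1$ surgery along this annulus gives a negative definite cobordism with boundary $S^3_1(K)\sqcup-S^3_1(K_S)$. The group $\pi_1(S^3_1(K_S))$ is normally generated by the meridian of $K_S$, which is the inverse of the longitude in this group. So Proposition \ref{prop:energy} applies, and together with Lemma \ref{lem:r0} and Theorem \ref{thm:NST}(1) it yields
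$$(c-1)\delta\le\En(S^3_1(K_S))\le8\pi^2r_0(S^3_1(K_S))\le8\pi^2r_0(S^3_1(K)).$$
This contradicts the choice of $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tower}]
Let $Q_\ell^+$ be the tower of height $\ell$ with a single positive kink in each stage. Attach standard $2$-handles at all the kinks of the top stage of $Q$, except for one positive kink at the end of the given branch. This cancels every kink off the branch, and exhibits $Q$ as a subset of $Q_\ell^+$ with the same attaching region.

Let $J$ be any knot, with tubular neighborhood $V$. Then $V\times[0,1]\subset S^3\times[0,1]$ is a kinky handle with one positive kink. Its attaching circle is $D(J,0)$ at one end, and the next stage is to be attached along the zero-framed $J$ at the other. Stacking $\ell$ such handles shows that the $\ell$-fold iterated positive double of the right-handed trefoil bounds $Q_\ell^+$. This knot therefore bounds every Casson handle embedded in $Q$ with the same attaching region, and Theorem \ref{thm:knot} applies to it.
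\end{proof}

\subsection{Casson handles in the $K3$ surface}

In a closed manifold, the upper bound on energy comes from the intersection form. The next lemma is the argument of Fintushel and Stern \cite{FS}, carried out with a cylindrical end as in \cite{Furuta,HK}. Compare also \cite{Daemi}.

\begin{lemma}\label{lem:E8}
Let $Z$ be a compact four-manifold with $H_1(Z;\Z)=0$, whose boundary is a homology sphere $Y$. If its intersection form is $p(-E_8)\oplus m\langle-1\rangle$ with $p\ge1$, then $\En(Y)\le4\pi^2$.
\end{lemma}

\begin{proof}
Fix a metric on $Y$, and attach the corresponding cylindrical end to $Z$. Choose a vector $e$ of square $-2$ in a $-E_8$ summand. Consider anti-self-dual $SO(3)$ connections with $w_2\equiv e$ and $p_1=-2$ which are asymptotic to the trivial connection. They have energy $4\pi^2$, and their moduli space has expected dimension one.

The reducible points correspond to pairs $\pm e'$, where $e'=e+2f$ has square $-2$. This condition says that $e\cdot f=-f\cdot f$, so $|f\cdot f|\le2$ by the Cauchy--Schwarz inequality, with equality only if $f=-e$. A vector of square $-1$ is orthogonal to $e$, and so cannot occur as $f$. Hence there is exactly one reducible. After a generic perturbation on a compact set, the moduli space is a one-manifold with a single boundary point, and is therefore not compact.

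Bubbling is impossible, since it requires energy $8\pi^2$. By the compactness theorem for cylindrical ends \cite{MMR} (see also \cite{HK}), a divergent sequence has a broken limit containing at least one non-constant trajectory on $\R\times Y$. The last such trajectory ends at the trivial connection and has energy in $(0,4\pi^2]$. It cannot also start at the trivial connection, since its energy would then be a multiple of $8\pi^2$. As $Y$ is a homology sphere, it lifts to $SU(2)$. Thus $4\pi^2$ is sufficient.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K3}]
Choose $c$ with $(c-1)\delta>4\pi^2$. Suppose that on each Hopf link, one of the two Casson handles has no $c$-fast positive branch. For the $i$th link, choose a truncation $S_i$ of delay $c$ of that handle. For the other handle choose any truncation $S_i'$, for instance the one whose ends lie in the second stage.

Apply Proposition \ref{prop:annulus} to all $2q$ handles. In the resulting blow-up of $X$, let $P$ be the union of the original four-ball, the $2q$ new balls, and tubular neighborhoods of the $2q$ annuli. The capped annuli represent the same homology classes as the cores of the Casson handles, so $P$ carries the summand $qH$.

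The boundary $Y$ of $P$ is obtained by gluing the exteriors of the knots $K_{S_i}$ and $K_{S_i'}$ to the exterior of the Hopf links, matching meridians with meridians and longitudes with longitudes. Hence $Y$ is the connected sum over $i$ of the splices of $K_{S_i}$ and $K_{S_i'}$. In particular it is a homology sphere. The complement $Z$ of $P$ then has $H_1(Z;\Z)=0$ and intersection form $p(-E_8)\oplus m\langle-1\rangle$, where $m$ is the number of blow-ups. By Lemma \ref{lem:E8}, $\En(Y)\le4\pi^2$.

On the other hand, killing the longitude of $K_{S_i}$ kills the meridian of $K_{S_i'}$, and hence the whole group of $K_{S_i'}$. This kills the meridian of $K_{S_i}$, and hence its group as well. So the longitudes of the $K_{S_i}$ normally generate $\pi_1(Y)$. Proposition \ref{prop:energy} now gives $\En(Y)\ge(c-1)\delta>4\pi^2$, a contradiction.
\end{proof}

\end{document}
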